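# An Eilenberg–Ganea theorem for topological complexity, and why it needs the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farber asked for a description of the topological complexity $\mathrm{TC}(\pi)$ of a $K(\pi,1)$ analogous to the Eilenberg–Ganea formula $\mathrm{cat}=\mathrm{cd}$. We prove that, for every countable group, $\mathrm{TC}(\pi)$ is a relative projective dimension over the spherical group ring. We also show that the sphere spectrum is necessary. There are closed aspherical $d$-manifolds with $\mathrm{TC}\ge(2-\varepsilon)d$ for which zero-divisors and weights in ordinary cohomology, with arbitrary local coefficients, give no lower bound above $(1+\varepsilon)d$. An unbounded gap occurs over every ring spectrum that kills a nonzero stable homotopy class of spheres. Along the way we show that, up to homotopy, tori are the only finite aspherical complexes with $\mathrm{TC}=\mathrm{cat}$.

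## 1. Introduction

The topological complexity $\mathrm{TC}(X)$ is the least $k$ such that $X\times X$ is covered by $k+1$ open sets over which the path fibration $X^{[0,1]}\to X\times X$ has sections. This is one less than the convention of [FG1].

Write $\mathrm{TC}(\pi)=\mathrm{TC}(K(\pi,1))$. By the theorems of Eilenberg–Ganea [EG] and Stallings–Swan, the Lusternik–Schnirelmann category of $K(\pi,1)$ is the cohomological dimension $\operatorname{cd}\pi$. Farber [F, §31] asked for a corresponding description of $\mathrm{TC}(\pi)$. The problem has remained open; see the introduction of [Or] for a recent account.

### Previous results

Let $G=\pi\times\pi$ act on the set $\pi$ by $(a,b)x=axb^{-1}$. The *canonical class* $\mathfrak v\in H^1(G;I)$ of Costa and Farber [CF] is the class of the extension $0\to I\to\mathbb Z\pi\to\mathbb Z\to0$. Its height is
$$h_{\mathbb Z}(\pi)=\sup\{k:\mathfrak v^k\neq0\in H^k(G;I^{\otimes k})\}.$$
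The best general bounds are
$$\operatorname{cd}\pi\le h_{\mathbb Z}(\pi)\le \mathrm{TC}(\pi)\le\min\bigl\{\operatorname{cd}G,\ \max(3,\operatorname{cd}_{\mathcal D}G)\bigr\}.$$
Here $\operatorname{cd}G\le2\operatorname{cd}\pi$, and $\operatorname{cd}_{\mathcal D}$ is the Bredon cohomological dimension for the family generated by the diagonal subgroup. The Bredon bound is due to Farber, Grant, Lupton and Oprea [FGLO]; see also [JK].

The height dominates the usual lower bounds: zero-divisor cup length, weights [FG2], the subgroup bounds of [GLO2, FGLO], and the Bredon lower bound of [FGLO] (see Section 2). The spectral sequence methods of [FM, EFMO, Mi] estimate it from below.

The height is known to be sharp at the top of its range. If $K(\pi,1)$ has dimension $d\ge2$, then $\mathrm{TC}(\pi)=2d$ if and only if $\mathfrak v^{2d}\ne0$ ([CF], [FG1, Theorem 2]). In particular $\mathrm{TC}=h_{\mathbb Z}$ for the Klein bottle [CV] and for closed negatively curved manifolds [D2]. To my knowledge, no group with $\mathrm{TC}\neq h_{\mathbb Z}$ was known.

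### New results

Let $\mathbb S$ be the sphere spectrum and $\mathbb S[\pi]=\Sigma^\infty_+\pi$. In the derived category of $\mathbb S[G]$-modules, that is, of $\mathbb S[\pi]$-bimodules, form the cofibre sequence
$$\mathbb S[\pi]\longrightarrow\mathbb S\xrightarrow{\ v\ }C .$$

**Theorem A.** *For a countable group $\pi$ and $k\ge0$, the following are equivalent.*

1. $\mathrm{TC}(\pi)\le k$.
2. *The smash power $v^{k+1}:\mathbb S\to C^{\wedge(k+1)}$ is zero.*
3. *The bimodule $\mathbb S$ is a retract of a bimodule having a filtration with $k+1$ quotients, each of the form $\mathbb S[\pi]\wedge M$ with the diagonal $G$-action.*

If one replaces $\mathbb S$ by $\mathbb Z$ and bimodules by left modules, conditions 2 and 3 say that $\operatorname{cd}\pi\le k$. So Theorem A is a direct counterpart of the Eilenberg–Ganea theorem.

One would like to replace $\mathbb S$ by $\mathbb Z$ in Theorem A itself, which would give $\mathrm{TC}=h_{\mathbb Z}$. This fails by asymptotically the largest possible margin, and so does the Bredon upper bound.

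**Theorem B.** *Let $\varepsilon>0$.*

(a) *There is a closed aspherical manifold, of some dimension $d>0$, whose fundamental group satisfies*
$$h_{\mathbb Z}(\pi)\le(1+\varepsilon)d\qquad\text{and}\qquad \mathrm{TC}(\pi)\ge(2-\varepsilon)d .$$

(b) *There is another with $\mathrm{TC}(\pi)\le(1+\varepsilon)d$ and $\operatorname{cd}_{\mathcal D}(\pi\times\pi)\ge2d$.*

For a nonzero ring spectrum $R$, let $h_R(\pi)$ be the supremum of those $k$ for which the composite $\mathbb S\xrightarrow{v^k}C^{\wedge k}\to R\wedge C^{\wedge k}$ is nonzero. Then $h_{H\mathbb Z}=h_{\mathbb Z}$, and Theorem A says that $h_{\mathbb S}=\mathrm{TC}$.

**Theorem C.** *Suppose that $\pi_*\mathbb S\to\pi_*R$ is not injective. Then there are $\delta>0$ and closed aspherical manifolds of arbitrarily large dimension $d$ with $\mathrm{TC}(\pi)-h_R(\pi)\ge\delta d$.*

This applies to $KU$, $KO$, $MU$, $BP$, $tmf$ and the Morava $K$-theories. In this sense, the topological complexity of aspherical manifolds depends on every element of the stable homotopy groups of spheres.

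The borderline case of Theorem A rests on a rigidity theorem. It extends the result of [GLO1] that $\mathbb Z$ is the only group with $\mathrm{TC}=1$. We write $\operatorname{hd}$ for homological dimension.

**Theorem D.** *Suppose that $\operatorname{hd}\pi=\operatorname{cd}\pi=d<\infty$, as holds when there is a finite $K(\pi,1)$. If $\mathfrak v^{d+1}=0$, then $\pi\cong\mathbb Z^d$. In particular, a finite aspherical complex has $\mathrm{TC}=\mathrm{cat}$ if and only if it is homotopy equivalent to a torus.*

As a consequence, the Iwase–Sakai conjecture holds for all finite aspherical complexes (Corollary 4.1).

### Method

The main new tool is Theorem 5.1. For a flat torus bundle with finite holonomy over an aspherical base $Y$, it computes $h_R$ up to an error independent of the dimension of the fibre. The answer is governed by Euler classes of certain bundles over $Y\times Y$. Enlarging the fibre therefore turns the vanishing or nonvanishing of one Euler class into an arbitrarily large difference in height. The Kan–Thurston theorem lets us prescribe these Euler classes.

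## 2. Euler classes

We use local systems of spectra, or parametrized spectra [CJ, MS]. Over $BG$ these are the same as $\mathbb S[G]$-modules. For a system $\mathcal A$ over $B$, put $H^i(B;\mathcal A)=[\mathbb S,\Sigma^i\mathcal A]_B$. For $u\in H^0(B;\mathcal A)$, let $u_R$ be its image in $H^0(B;R\wedge\mathcal A)$.

A fibration $E\to B$ determines a system $\mathbb S[E]$ with fibres $\Sigma^\infty_+E_b$. Its *Euler class* is defined by the cofibre sequence
$$\mathbb S[E]\to\mathbb S\xrightarrow{e(E)}C(E).$$
The fibres of $C(E)$ are the suspension spectra of the unreduced suspensions of the $E_b$. We write $e_R(E)=e(E)_R$. For the sphere bundle of an $R$-oriented vector bundle, the Thom isomorphism identifies $e_R$ with the usual Euler class. If $\pi_1B$ acts on a space $K$, we write $e(K)$ for the Euler class of the associated *$K$-bundle*.

We need four standard facts.

**(E1)** A class $u\in H^0(B;\mathcal A)$ vanishes on $E$ if and only if it factors through $e(E)$. This holds because $H^0(E;\mathcal A)=[\mathbb S[E],\mathcal A]_B$. It has three consequences:

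- $e(E)$ vanishes on every space over $B$ that lifts to $E$;
- if $u$ vanishes on $E$ and $e_R(E)=0$, then $u_R=0$;
- if there is a map $E\to E'$ over $B$ and $e_R(E)=0$, then $e_R(E')=0$.

**(E2)** The Euler class of a fibrewise join is the product of the Euler classes.

**(E3)** If $B$ is the union of two open sets, or two subcomplexes, on which $u$ and $u'$ respectively vanish, then $uu'=0$.

**(E4)** Suppose that the fibres of $\mathcal A$ have no homotopy below degree $n$, and that the cohomology of $B$ with all local coefficients vanishes in degrees $\ge n$. Then $H^0(B;\mathcal A)=0$, by obstruction theory.

Let $X=K(\pi,1)$, and let $J_k$ be the join of $k+1$ copies of the $G$-set $\pi$. It is a $(k-1)$-connected simplicial complex of dimension $k$. The path fibration is fibre homotopy equivalent to the $J_0$-bundle over $X\times X=BG$. Schwarz's join criterion [Sc] therefore gives, as in [FGLO, Theorem 2.1],
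$$\mathrm{TC}(\pi)\le k\iff\text{the $J_k$-bundle has a section.}\tag{1}$$
By (E2), $v^{k+1}=e(J_k)$. Hence
$$h_R(\pi)\le k\iff e_R(J_k)=0,\tag{2}$$
and $h_R\le h_{\mathbb S}\le \mathrm{TC}$. Since $H\mathbb Z\wedge C=\Sigma HI$, we have $(v^k)_{H\mathbb Z}=\pm\mathfrak v^k$.

We can now see why $h_{\mathbb Z}$ dominates the usual bounds. The following classes in $H^*(G;M)$ all vanish on the $J_{k-1}$-bundle: products of $k$ zero-divisors, classes of weight at least $k$, and degree $k$ classes coming from Bredon cohomology. The system $HM$ is a retract of $H\mathbb Z\wedge HM$, so by (E1) all these classes are zero when $\mathfrak v^k=0$.

Likewise, suppose that $H\le G$ acts freely on $\pi$. An $H$-map $\pi\to H$ carries $\mathfrak v|_H$ to the Berstein class of $H$, whose height is $\operatorname{cd}H$ [DR]. Thus $h_{\mathbb Z}(\pi)\ge\operatorname{cd}H$. Taking $H=\pi\times1$ gives $h_{\mathbb Z}(\pi)\ge\operatorname{cd}\pi$.

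## 3. Proof of Theorem D

We may assume $d\ge1$. Write $I^j=I^{\otimes j}$, and write $I_A$ for the augmentation ideal of a subgroup $A$. The elements of $\pi$ with finitely many conjugates form a subgroup $\Phi$. Since $\pi$ is torsion-free, $\Phi$ is abelian by a theorem of Neumann [N]. Assume that $\mathfrak v^{d+1}=0$.

**Claim.** *For every $\pi$-module $M$, each $c\in H_d(\pi;M)$ comes from $H_d(A;M)$ for some finitely generated abelian normal subgroup $A$.*

The connecting map of the sequence of $G$-modules
$$0\to I^{d+1}\to\mathbb Z\pi\otimes I^d\to I^d\to0$$
is multiplication by $\mathfrak v$. So $\mathfrak v^d$ lifts to $H^d(G;\mathbb Z\pi\otimes I^d)$. Restrict a lift to $\pi=\pi\times1$. This gives a class $z\in H^d(\pi;\mathbb Z\pi\otimes I^d)$ lifting $\beta^d$, where $\beta=\mathfrak v|_{\pi\times 1}$ is the Berstein class.

Each $(1,g)$ centralizes $\pi\times1$, and $z$ is restricted from $G$. Therefore $z$ is fixed by the coefficient automorphism that multiplies every tensor factor on the right by $g^{-1}$. The same is then true of
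$$z\cap c\in(\mathbb Z\pi\otimes I^d\otimes M)_\pi\cong I^d\otimes M,$$
where $[1\otimes x\otimes m]$ corresponds to $x\otimes m$. Under this isomorphism the automorphism becomes
$$x\otimes m\longmapsto gxg^{-1}\otimes gm .$$

As in [FM], use the basis $(x_1-1)\otimes\dots\otimes(x_d-1)$ of $I^d$, where $x_i\in\pi\setminus\{1\}$. Conjugation permutes this basis. The support of $z\cap c$ is thus a finite, conjugation-invariant set of $d$-tuples. The entries of these tuples generate a finitely generated subgroup $A\le\Phi$, normal in $\pi$, and $z\cap c\in I_A^d\otimes M$. Consequently $\beta^d\cap c$ is the image of some $w\in(I_A^d\otimes M)_A$.

Dimension shifting gives a commutative diagram with exact rows, in which the left horizontal maps are cap products with the $d$-th powers of the Berstein classes:
$$\begin{array}{ccccccc}
0&\to&H_d(A;M)&\to&(I_A^d\otimes M)_A&\to&I_A^{d-1}\otimes M\\
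&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H_d(\pi;M)&\to&(I^d\otimes M)_\pi&\to&I^{d-1}\otimes M .
\end{array}$$
The right vertical map is injective, because $I_A$ is a direct summand of $I$ as an abelian group. Hence $w$ comes from an element of $H_d(A;M)$, and this element maps to $c$. The Claim follows.

Since $\operatorname{hd}\pi=d$, we can apply the Claim to some $c\neq0$. The resulting normal subgroup $A$ is free abelian of rank exactly $d$.

Since $\operatorname{cd}\pi=d$, there is a free module $F$ with $H^d(\pi;F)\ne0$ [Br, VIII.2.3]. By Poincaré duality for $A$, the group $H^j(A;F)$ vanishes for $j\ne d$, and $H^d(A;F)$ is $F_A$ twisted by a sign character. The latter is a free $\mathbb Z[\pi/A]$-module. The Hochschild–Serre spectral sequence gives
$$H^d(A;F)^{\pi/A}=H^d(\pi;F)\ne0,$$
so $\pi/A$ is finite.

Thus $\pi$ is the fundamental group of a closed flat $d$-manifold. Apply the Claim again, with $M$ the orientation module and $c$ the fundamental class. We obtain an abelian subgroup $A'$ of rank $d$, hence of finite index, such that $H_d(A';M)\to H_d(\pi;M)=\mathbb Z$ is onto. The image of this map is $[\pi:A']\mathbb Z$. So $\pi=A'\cong\mathbb Z^d$.

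The last statement of the theorem follows because $\mathrm{cat}=\mathrm{cd}$ and $\mathrm{TC}(\mathbb Z^d)=d$. ∎

## 4. Proof of Theorem A

**$2\Leftrightarrow3$.** This is a standard nilpotence argument; compare [MNN]. The fibre of $v^{k+1}$ has a filtration with quotients $\mathbb S[\pi]\wedge C^{\wedge j}$ for $0\le j\le k$. If $v^{k+1}=0$, then $\mathbb S$ is a retract of this fibre.

Conversely, $v\wedge\mathbb S[\pi]=0$, because the diagonal of $\pi$ splits the projection $\mathbb S[\pi]\wedge\mathbb S[\pi]\to\mathbb S[\pi]$. If $M'\to M\to M''$ is a cofibre sequence with $v^a\wedge M'=0$ and $v^b\wedge M''=0$, then $v^{a+b}\wedge M=0$. So $v^{k+1}$ annihilates every filtered module as in condition 3, and every retract of one.

**$1\Rightarrow2$.** This follows from (1) and (E1).

**$2\Rightarrow1$.** Suppose that $e(J_k)=0$. Then $d=\operatorname{cd}\pi\le h_{\mathbb Z}(\pi)\le k$.

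If $\pi$ is abelian, then $G$ acts on $J_k$ through the homomorphism $(a,b)\mapsto ab^{-1}$. There is a $\pi$-map $E\pi\to J_k$ because $\operatorname{cat}K(\pi,1)=d\le k$. The composite
$$EG\to E\pi\to J_k\tag{3}$$
is a $G$-map, and gives the required section.

Now let $\pi$ be nonabelian. We first show that
$$k\ge2\quad\text{and}\quad\operatorname{cd}G\le2k-1.\tag{4}$$
If $\operatorname{hd}\pi=d$, then Theorem D gives $k\ge d+1\ge2$, and $\operatorname{cd}G\le2d\le2k-2$. Otherwise $1\le\operatorname{hd}\pi\le d-1$, so $k\ge d\ge2$. Countable groups satisfy $\operatorname{cd}\le\operatorname{hd}+1$ [Bi, Theorem 4.6]. Hence $\operatorname{cd}G\le2(d-1)+1\le2k-1$ in this case too.

The inequalities (4) put us in the range where the stable Euler class is a complete obstruction [CJ, KW]. We recall the argument. Let $L$ be the fibrewise homotopy fibre of $\Omega^\infty\mathbb S[J_k]\to\Omega^\infty\mathbb S$ over the unit. Since $e(J_k)=0$, the fibration $L\to BG$ has a section.

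There is a natural map from the $J_k$-bundle to $L$. On a fibre, after a choice of base point, it is the stabilization $J_k\to\Omega^\infty\Sigma^\infty J_k$. By Freudenthal's theorem its homotopy fibre $F$ is $(2k-2)$-connected. The obstructions to lifting the section lie in the groups $H^{j+1}(G;\pi_jF)$ with $j+1\ge2k$. These vanish by (4), so $\mathrm{TC}(\pi)\le k$ by (1). ∎

The *monoidal* complexity $\mathrm{TC}^M$ is defined like $\mathrm{TC}$, except that each open set must contain the diagonal and each section must assign the constant path to $(x,x)$. Iwase and Sakai [IS] conjectured that $\mathrm{TC}^M=\mathrm{TC}$. Dranishnikov [D1] proved this when $\mathrm{TC}(X)>\dim X$, and we use his argument.

**Corollary 4.1.** *Every finite aspherical complex $X$ satisfies $\mathrm{TC}^M(X)=\mathrm{TC}(X)$.*

*Proof.* Let $k=\mathrm{TC}(X)$. The $(k+1)$-fold fibrewise join of the path fibration has a canonical section over the diagonal, given by constant paths with equal weights. A global extension of this section shows that $\mathrm{TC}^M\le k$. By homotopy extension, it suffices to find a section of the $J_k$-bundle that is homotopic to the canonical one over the diagonal.

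If $\pi$ is nonabelian, then $k>\operatorname{cd}\pi$ by Theorem D, so all sections over the diagonal are homotopic. If $\pi$ is abelian, the bundle is trivial over the diagonal and the canonical section is constant. Over the diagonal the section (3) factors through the contractible space $E\pi$. Since $J_k$ is connected, the two sections are homotopic. ∎

## 5. Torus bundles with finite holonomy

Fix the following data:

- a finite connected aspherical simplicial complex $Y$ of dimension $m$, with fundamental group $\Gamma$;
- an epimorphism $\rho:\Gamma\to Q$ onto a finite group, with associated connected $Q$-cover $\widehat Y$;
- a $\mathbb ZQ$-module $\Lambda$ that is free abelian of rank $N$.

Put $V=\Lambda\otimes\mathbb R$ and $T=V/\Lambda$. The space $X=(T\times\widehat Y)/Q$ is aspherical, with fundamental group $\pi=\Lambda\rtimes\Gamma$.

Let $\Delta^Q$ be the simplex with vertex set $Q$. For nonempty $\sigma\subseteq Q$, set
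$$V_\sigma=\{x\in V: qx=q'x\text{ for all }q,q'\in\sigma\}.$$
For $-1\le c\le N$, let $K_c\subseteq\Delta^Q$ be the subcomplex of those $\sigma$ with $\dim V_\sigma\ge N-c$. It is invariant under the action $(a,b)q=aqb^{-1}$ of $Q\times Q$, so it defines a bundle over $Y\times Y$. Note that $K_{-1}$ is empty and $K_N$ is contractible. Define
$$c_R=\min\{c: e_R(K_c)=0\text{ over }Y\times Y\}\in\{0,\dots,N\}.$$

**Theorem 5.1.** *For every nonzero ring spectrum $R$,*
$$N+c_R-2m\ \le\ h_R(\pi)\ \le\ N+c_R+2m+|Q|-1 .$$

*Proof of the upper bound.* Put $c=c_R$ and $k=N+c+2m+|Q|-1$. The $K_c$-bundle over $X\times X$ has total space
$$B=(T^2\times\widehat Y^2\times K_c)/Q^2,$$
where $T^2$ means $T\times T$. Its $R$-Euler class is zero. By (E1) and (2), it suffices to lift $B\to X\times X$ to the $J_k$-bundle. We do this by a dimension argument of the kind used in [Gr].

Let $T^{*Q}$ be the join of copies of $T$ indexed by $Q$. Let $(a,b)\in Q^2$ send $x$ in the $q$-th copy to $ax$ in the $aqb^{-1}$-th copy. The formula
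$$\Bigl(x_1,x_2,y_1,y_2,\sum t_q\,q\Bigr)\longmapsto\Bigl(y_1,y_2,\sum t_q\,(x_1-qx_2)_q\Bigr)$$
is equivariant, so it induces a map $f:B\to(\widehat Y^2\times T^{*Q})/Q^2$.

For $\sigma\in K_c$, the image of the homomorphism $(x_1,x_2)\mapsto(x_1-qx_2)_{q\in\sigma}$ is a torus of dimension $2N-\dim V_\sigma\le N+c$. Before dividing by the free action of $Q^2$, the image of $f$ is therefore a finite union of products of $\widehat Y^2$, an open simplex, and such a torus. So the compact metrizable space $f(B)$ has covering dimension at most $k$.

A fibre of $f$ is homeomorphic to a fibre of the map before passing to quotients. On it, $y_1$ and $y_2$ are constant, and for some fixed $q$ the difference $x_1-qx_2$ is a constant $x_0$. The two projections of this fibre to $X$ are
$$[x_1,y_1]=[qx_2+x_0,\,y_1]\qquad\text{and}\qquad[x_2,y_2]=[qx_2,\,qy_2].$$
They are homotopic because $T$ and $\widehat Y$ are connected.

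Since $X$ is an ANR, the projections are homotopic on a neighbourhood of the fibre. Since $f$ is a closed map, $f(B)$ has an open cover such that they are homotopic on the preimage of each member. This cover has a refinement consisting of $k+1$ families of pairwise disjoint open sets [Os].

Thus $B$ is covered by $k+1$ open sets on which the projections are homotopic. Each of these sets lifts to the path space, hence to the $J_0$-bundle. A partition of unity now gives a lift of $B$ to the $J_k$-bundle.

*Proof of the lower bound.* Put $c=c_R-1$ and $k=N+c-2m$. We may assume $k\ge0$, and we must show that $e_R(J_k)\ne0$. By (E1), it suffices to find a class $u$ over $X\times X$ that vanishes on the $J_k$-bundle and has $u_R\ne0$.

Collapsing the complement of a small invariant ball about $0$ gives a $Q^2$-map $T^2_+\to S^{V\oplus V}$. It defines a map $\tau:\mathbb S[T^2]\to\mathbb S^{V\oplus V}$ of systems over $Y\times Y$, or equivalently a class $\tau\in H^0(X\times X;\mathbb S^{V\oplus V})$. Set
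$$u=\tau\cdot e(K_c).$$

*Step 1: $u_R\ne0$.* Embed $T^2$ equivariantly in a representation $W$ of $Q^2$. Its tangent bundle is equivariantly trivial with fibre $V\oplus V$. So its normal bundle in $W\oplus V\oplus V$ is equivariantly trivial with fibre $W$. The Pontryagin–Thom collapse, followed by the collapse above, is an equivariant map
$$S^{W\oplus V\oplus V}\to S^W\wedge T^2_+\to S^W\wedge S^{V\oplus V}$$
of degree $\pm1$. It is therefore an equivalence of local systems, and so $\tau$ has a right inverse.

It follows that, for every system $\mathcal A$ over $Y\times Y$, multiplication by $\tau$ is injective:
$$H^0(Y^2;\mathcal A)=[\mathbb S^{V\oplus V},\mathbb S^{V\oplus V}\wedge\mathcal A]_{Y^2}\hookrightarrow[\mathbb S[T^2],\mathbb S^{V\oplus V}\wedge\mathcal A]_{Y^2}=H^0(X^2;\mathbb S^{V\oplus V}\wedge\mathcal A).$$
Since $e_R(K_c)\neq0$, we get $u_R\ne0$.

*Step 2: $u$ vanishes on $EG\times_GJ_k$.* The homomorphism $\pi\to Q$ induces an equivariant simplicial map $\theta:J_k\to\Delta^Q$. Let $J'=\theta^{-1}(K_c)$. In the barycentric subdivision of $J_k$, let $J''$ be the subcomplex spanned by the barycentres of the simplices not in $J'$. The open sets $J_k\setminus J''$ and $J_k\setminus J'$ cover $J_k$, and they deformation retract equivariantly onto $J'$ and $J''$ respectively.

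By (E1), $e(K_c)$ vanishes on $EG\times_GJ'$. By (E3), it remains to show that $\tau$ vanishes on $EG\times_GJ''$.

An element $(a,b)\in\Lambda^2$ fixes an element of $\pi$ lying over $q\in Q$ exactly when $a=qb$. So the stabilizer in $\Lambda^2$ of a simplex $s$ of $J_k$ is isomorphic to $\Lambda\cap V_{\theta(s)}$. If $s$ is not in $J'$, this is free abelian of rank at most $N-c-1$.

Now $EG\times_GJ''$ fibres over $Y\times Y$, and the fibre is the Borel construction of $\Lambda^2$ acting on $J''$. By the isotropy and Serre spectral sequences, its cohomology with any local coefficients vanishes above degree
$$2m+k+(N-c-1)=2N-1 .$$
The fibres of $\mathbb S^{V\oplus V}$ are $2N$-spheres, so $\tau$ vanishes there by (E4). ∎

### A family of examples

Suppose that $Q=Q_1\times\dots\times Q_r$, with each $Q_i$ cyclic of order $\ell_i\ge2$. Let $n$ be any positive common multiple of the Euler totients $\varphi(\ell_i)$. Let $\Lambda_i$ be a sum of copies of $\mathbb Z[e^{2\pi\sqrt{-1}/\ell_i}]$ of total rank $n$, on which $Q_i$ acts faithfully by roots of unity. Take $\Lambda=\bigoplus\Lambda_i$, and call the resulting space $X_n$ and its group $\pi^{(n)}$.

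The group $Q_i$ acts freely on the nonzero vectors of $\Lambda_i\otimes\mathbb R$. So the codimension of $V_\sigma$ is $n$ times the number of coordinates that are not constant on $\sigma$. In particular $c_R$ is a multiple of $n$.

Let $P_t\subseteq\prod_i\Delta^{Q_i}$ be the set of points with at most $t$ coordinates that are not vertices. Regard points of simplices as probability measures. Taking marginals gives an equivariant map $K_{tn}\to P_t$, and taking product measures gives an equivariant map $P_t\to K_{tn}$. Hence, by (E1), $c_R=nt_R$, where
$$t_R=\min\{t:e_R(P_t)=0\text{ over }Y\times Y\}\le r$$
is independent of $n$. Theorems 5.1 and A now give, with $(Y,\rho)$ fixed and $n\to\infty$,
$$\dim X_n=rn+m,\qquad h_R(\pi^{(n)})=(r+t_R)n+O(1),\qquad \mathrm{TC}(\pi^{(n)})=(r+t_{\mathbb S})n+O(1).\tag{5}$$

Since $(\prod\Delta^{Q_i})/P_{r-1}=\bigwedge(\Delta^{Q_i}/Q_i)$, we have $e(P_{r-1})=e(Q_1)\cdots e(Q_r)$. Therefore
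$$t_R=r\iff\bigl(e(Q_1)\cdots e(Q_r)\bigr)_R\ne0.\tag{6}$$

Two classical results supply suitable bases $Y$.

**Kan–Thurston theorem** ([KT]; finite version in [Ma]). For every finite connected complex $B$ there are a finite aspherical complex $Y_0$ and a map $Y_0\to B$ that is onto on $\pi_1$ and induces isomorphisms on cohomology with all local coefficients from $B$. By the Atiyah–Hirzebruch spectral sequence, it induces isomorphisms $H^*(B;\mathcal A)\to H^*(Y_0;\mathcal A)$ for all local systems of spectra $\mathcal A$ on $B$.

**Davis's reflection trick** [Da, Chapter 11]. Every finite aspherical complex $Y$ is a homotopy retract of a closed aspherical PL manifold $Y'$.

If we pull $\rho$ back along the retraction $Y'\to Y$, then every $t_R$ is unchanged, by naturality. So (5) is always realized by closed aspherical manifolds $X_n$, at the cost of changing $m$ and the bounded error terms.

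## 6. Proof of Theorem B

Take $Q_i=\{\pm1\}$ for all $i$. Then $P_t$ is the $t$-skeleton of the cube $[-1,1]^r$.

### Part (a)

We use an Euler class for $\mathbb Z/4$ that vanishes in cohomology but not in $K$-theory. This phenomenon is familiar from work on the level of projective spaces [St].

Let $r=2s\ge6$, and let $L=S^{2r+1}/(\mathbb Z/4)$ be the standard lens space. Let $\eta$ be its canonical complex line bundle, and let $\lambda$ be its nontrivial real line bundle. Then $\lambda\otimes\mathbb C=\eta^2$, and by [At, §2.7]
$$K^0(L)=\mathbb Z[\eta]/\bigl(\eta^4-1,\ (1-\eta)^{r+1}\bigr).$$
The ring map to $\mathbb Z[i]/(1-i)^{r+1}$ given by $\eta\mapsto i$ sends $(1-\eta^2)^s$ to $2^s$. This is a unit multiple of $(1-i)^r$, so
$$(1-\eta^2)^s\ne0.\tag{7}$$

Let $Y_0\to L$ be a Kan–Thurston map, and put
$$Y=Y_0\vee S^1_1\vee\dots\vee S^1_r .$$
On $\pi_1Y_0$, let every coordinate of $\rho$ be the monodromy of $\lambda$. Let $\rho$ send the $i$-th circle to the generator of $Q_i$. Then $\rho$ is onto.

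*We have $t_{\mathbb S}=r$.* Over $Y_0\times\{*\}$, the join of the $Q_i$-bundles is the sphere bundle of $\lambda^{\oplus r}=(\eta^2)^{\oplus s}$. Its $K$-theory Euler class is nonzero by (7). Hence its stable Euler class is nonzero, and (6) applies.

*We have $t_{H\mathbb Z}\le5$.* Pull $\lambda$ and $\eta$ back to $Y$ along the retraction onto $Y_0$. Let $\mu_i$ be the pullback of the Möbius bundle along the retraction onto $S^1_i$. For a line bundle $\xi$ over $Y$, write $\bar\xi=\mathrm{pr}_1^*\xi\otimes\mathrm{pr}_2^*\xi$. The $Q_i$-bundle over $Y\times Y$ is the unit sphere bundle of $\bar\lambda\otimes\bar\mu_i$.

The bundle $\mu_i$ has a section that vanishes at just one point, lying in $S^1_i\setminus\{*\}$. Taking external squares gives sections $\psi_i$ of $\bar\mu_i$, of which at most two vanish at any point of $Y\times Y$.

Let $E$ be the sphere bundle of $\bar\lambda\otimes\mathbb R^4$. Choose linear forms $f_1,\dots,f_r$ on $\mathbb R^4$, any four of which are independent. Over $E$ they define sections of $\bar\lambda$, of which at most three vanish at any point.

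So at each point of $E$, at most five of the sections $f_i\otimes\psi_i$ vanish. By compactness we can rescale so that, at each point, at most five have norm less than $1$. Retracting each line onto its unit interval then gives a map from $E$ to the $P_5$-bundle over $Y\times Y$.

Finally, $\bar\lambda\otimes\mathbb R^4=\bar\eta^2\oplus\bar\eta^2$ has integral Euler class $4c_1(\bar\eta)^2$. This is zero because $\bar\eta^4$ is trivial. Thus $e_{H\mathbb Z}(P_5)=0$ by (E1).

By (5) and Davis's trick, there are closed aspherical manifolds with
$$d=rn+O(1),\qquad h_{\mathbb Z}\le(r+5)n+O(1),\qquad \mathrm{TC}=2rn+O(1).$$
Choose $r>5/\varepsilon$, and then take $n$ large.

### Part (b)

Let $r\ge4$, let $Y$ be the closed orientable surface of genus $r$, and let $\rho$ be any epimorphism onto $Q$. Then $X_n$ is a closed aspherical manifold of dimension $d=rn+2$. The complex $P_4$ is $3$-connected and $\dim Y^2=4$, so the $P_4$-bundle has a section. Hence $\mathrm{TC}\le(r+4)n+O(1)$ by (5).

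The infinite join of copies of $\pi$ is a model for $E_{\mathcal D}G$ [FGLO]. The fixed set in it of a subgroup of $\Lambda^2$ is contractible if that subgroup lies in $\{(qb,b):b\in\Lambda\}$ for some $q\in Q$. Otherwise the fixed set is empty.

The same is true of the $\Lambda^2$-complex $\prod_i(V_i*V_i)$. Here $V_i=\Lambda_i\otimes\mathbb R$, and $(a,b)$ translates the two copies of $V_i$ by $a_i-b_i$ and $a_i+b_i$. The two spaces classify the same family of subgroups, so they are $\Lambda^2$-homotopy equivalent.

The quotient $(V_i*V_i)/\Lambda_i^2$ is the double mapping cylinder of two maps from a $2n$-torus to $n$-tori. It has nonzero rational homology in degree $2n+1$. By the Künneth formula, $E_{\mathcal D}G/\Lambda^2$ has nonzero homology in degree $r(2n+1)$.

There is a model for $E_{\mathcal D}G$ of dimension at most $\max(3,\operatorname{cd}_{\mathcal D}G)$; see [FGLO, §3]. Therefore $\operatorname{cd}_{\mathcal D}G\ge2rn+r\ge2d$. Choose $r>4/\varepsilon$, and then take $n$ large. ∎

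## 7. Proof of Theorem C

Let $0\ne\alpha\in\pi_j\mathbb S$ map to zero in $\pi_jR$. Replacing $R$ by its connective cover preserves this condition and cannot decrease $h_R$. So we assume that $R$ is connective.

Choose a prime $p$ such that $\alpha\notin\mathbb Z\cdot p\alpha$. Any prime dividing the order of $\alpha$ will do, or any prime at all if the order is infinite.

### Step 1: realizing $\alpha$ as an Euler class

Choose an odd integer $s\ge j+2$, and represent $\alpha$ by a map $a:S^{s+j}\to S^s$. Let $\kappa:S^s\to L=S^s/(\mathbb Z/p)$ be the standard lens space covering. Put
$$B=L\cup_{\kappa a}e^{s+j+1}.$$
Then $\pi_1B=\mathbb Z/p$. Let $\xi$ be the associated $S^s$-bundle over $B$.

Over $L$, the bundle $\xi=(S^s\times S^s)/(\mathbb Z/p)$ has the diagonal section. This section determines a lift of $e(\xi)$ to
$$H^0(B,L;C(\xi))=\pi_{s+j+1}\mathbb S^{s+1}=\pi_j\mathbb S,$$
namely the stable obstruction to extending it. Trivialize $\xi$ over the top cell by lifting that cell to the universal cover. On the boundary of the cell the section becomes $a$, so the obstruction is $\pm\alpha$. It follows that $e_R(\xi)=0$.

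On the other hand, $L$ has dimension $s$, so $H^{-1}(L;C(\xi))=H^s(L;\mathbb Z)=\mathbb Z$. The coboundary from this group to $\pi_j\mathbb S$ is pullback along $\kappa a$. Since $\kappa$ has degree $p$, the image of the coboundary is $\mathbb Z\cdot p\alpha$. This does not contain $\alpha$, so $e(\xi)\ne0$.

Let $F$ be the join of $s+1$ copies of $\mathbb Z/p$. Both $F$ and $S^s$ are free, $s$-dimensional, $(s-1)$-connected $\mathbb Z/p$-complexes, so there are equivariant maps between them in both directions. Take a Kan–Thurston map $Y_0\to B$. By (E1), the class
$$x=e(F)\in H^0(Y_0;C(F))$$
satisfies $x\ne0$ and $x_R=0$. The group containing $x$ is finitely generated, so we can choose $\ell\ge2$ such that $x$ is not divisible by $\ell$.

### Step 2: the base

Put $r=s+2$, $Q_1=\dots=Q_{r-1}=\mathbb Z/p$, and $Q_r=\mathbb Z/\ell$. Let
$$Y_1=Y_0\vee S^1_1\vee\dots\vee S^1_{r-1},\qquad Y=Y_1\vee S^1_r .$$
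On $\pi_1Y_0$, let the first $r-1$ coordinates of $\rho$ be the map to $\pi_1B$, and let the last coordinate be trivial. Send the $i$-th circle to a generator of $Q_i$.

Identify $F$ with $Q_1*\dots*Q_{r-1}$. The product in (6) is then $e(F)e(Q_r)$.

### Step 3: $t_R\le r-1$

Write $Y\times Y=U\cup U'$, where
$$U=Y_1\times Y_1,\qquad U'=(Y\times S^1_r)\cup(S^1_r\times Y).$$
The $Q_r$-bundle is trivial over $U$, so $e(Q_r)$ vanishes there.

The $F$-bundle is pulled back along the retraction $Y\times Y\to Y_1\times Y_1$, which carries $U'$ into $Y_1\vee Y_1$. This wedge consists of two copies of $Y_0$ and some circles. The fibres of $R\wedge C(F)$ are $s$-connected, so a class in $H^0(Y_1\vee Y_1;R\wedge C(F))$ is determined by its restrictions to the two copies of $Y_0$.

On each copy, $e_R(F)$ restricts to $x_R=0$. (On the second copy $\mathbb Z/p$ acts on $F$ through inversion, which gives an isomorphic $\mathbb Z/p$-space.) Hence $e_R(F)$ vanishes on $U'$. By (E3) and (6), $t_R\le r-1$.

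### Step 4: $t_{\mathbb S}=r$

Restrict to $Y_0\times S^1_r$. There the $F$-bundle is pulled back from $Y_0$, and the $Q_r$-bundle is pulled back from the connected $\ell$-fold cover of the circle.

Suppose that $e(F)e(Q_r)=0$. By the cofibre sequence
$$C(F)\wedge\mathbb S[Q_r]\to C(F)\to C(F)\wedge C(Q_r),$$
the class $e(F)$ lifts to $H^0(Y_0\times S^1_r;C(F)\wedge\mathbb S[Q_r])$.

Restricting the lift to $Y_0\times\{*\}$ gives classes $x_1,\dots,x_\ell\in H^0(Y_0;C(F))$ with sum $x$. The restriction is invariant under the monodromy of the circle, which permutes these classes cyclically. So they are all equal and $x=\ell x_1$, contrary to the choice of $\ell$. By (6), $t_{\mathbb S}=r$.

### Conclusion

By (5) and Davis's trick, there are closed aspherical manifolds of dimension $rn+O(1)$ with $\mathrm{TC}-h_R\ge n-O(1)$. Any positive $\delta<1/r$ proves the theorem. ∎
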